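\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newcommand\E{\mathbb{E}}
\newcommand\PP{\mathbb{P}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\N{\mathbb{N}}
\newcommand\cN{\mathcal{N}}
\newcommand\cQ{\mathcal{Q}}
\newcommand\cF{\mathcal{F}}
\newcommand\cB{\mathcal{B}}
\newcommand\cI{\mathcal{I}}
\newcommand\cZ{\mathcal{Z}}
\newcommand\cH{\mathcal{H}}
\newcommand\cK{\mathcal{K}}
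\newcommand\fA{\mathfrak{A}}
\newcommand\m{\mathsf{m}}
\newcommand\eps{\varepsilon}

\begin{document}

\title[A sum-product polynomial Szemer\'edi theorem]{A sum-product polynomial Szemer\'edi theorem in the integers and in fields of characteristic zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P_1,\dots,P_k$ be integer polynomials vanishing at $1$. We prove that every set of natural numbers of positive upper logarithmic density contains a configuration $\{x,\,xy,\,x+P_1(y),\dots,x+P_k(y)\}$ with $y>1$. The condition at $1$ is necessary. Earlier density theorems for such configurations allowed a single polynomial. We also prove the corresponding theorem in every countable field of characteristic zero. The main step constructs weights that concentrate a polynomial orbit in a system of finite order near the diagonal while nearly preserving its marginals. Over a field, this step rests on the unique ergodicity theorem of Ackelsberg, Jamneshan, and Shalom.
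\end{abstract}

\maketitle

\section{Introduction}

A theorem of Davenport and Erd\H{o}s \cite{DE} says that if $A\subseteq\N$ has positive upper logarithmic density, meaning that
\[
\limsup_{N\to\infty}\frac1{\log N}\sum_{n\le N}\frac{1_A(n)}n>0,
\]
then $A$ contains a pair $\{x,xy\}$ with $y>1$. By the polynomial Szemer\'edi theorem of Bergelson and Leibman \cite{BL}, it also contains $\{x,x+P_1(y),\dots,x+P_k(y)\}$ for infinitely many $y$, whenever $P_1,\dots,P_k\in\Z[y]$ have a common integer root. For colorings, Moreira \cite{Moreira} showed that the two kinds of pattern can be found together.

\begin{theorem}\label{thm:moreira}
Let $P_1,\dots,P_k\in\Z[y]$ vanish at $0$. Every finite coloring of $\N$ has a monochromatic set $\{x,xy,x+P_1(y),\dots,x+P_k(y)\}$ with $x,y\in\N$.
\end{theorem}

A version of Theorem \ref{thm:moreira} for logarithmic density needs a different normalization. If the configuration lies in $1+q\Z$, then $y\equiv1$ and hence $P_i(1)\equiv0\pmod q$. So all the polynomials must vanish at $1$. We show that there is no other obstruction.

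\begin{maintheorem}\label{thm:A}
Let $P_1,\dots,P_k\in\Z[y]$ vanish at $1$, and let $A\subseteq\N$ have positive upper logarithmic density. There is $L\in\N$ such that, for infinitely many products $y$ of $L$ primes, the set
\[
\{x\in\N:\ x,\ xy,\ x+P_1(y),\ \dots,\ x+P_k(y)\in A\}
\]
has positive upper logarithmic density.
\end{maintheorem}

Positive upper natural density is not enough, even for $\{x,xy\}$, by an example of Besicovitch \cite{Bes}. The number $L$ must depend on $A$, as the integers whose number of prime factors is divisible by a given modulus show.

Our second result concerns a countable field $K$. A \emph{double F\o lner sequence} $\Phi$ is a sequence of finite subsets of $K\setminus\{0\}$ that is F\o lner for both addition and multiplication. Such sequences exist \cite{BM}. Put $\overline d_\Phi(A)=\limsup_N|A\cap\Phi_N|/|\Phi_N|$.

\begin{maintheorem}\label{thm:B}
Let $K$ be a countable field of characteristic zero with double F\o lner sequences $\Phi,\Psi$. Let $P_1,\dots,P_k\in K[y]$ vanish at $1$. If $A\subseteq K$ and $\overline d_\Phi(A)>0$, then
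\[
\liminf_{N\to\infty}\frac1{|\Psi_N|}\sum_{y\in\Psi_N}\overline d_\Phi\big(\{x:\ x,\ xy,\ x+P_1(y),\dots,x+P_k(y)\in A\}\big)>0.
\]
\end{maintheorem}

Applying Theorem \ref{thm:A} to $A+c$, with $x=a+c$ and $y=1+b$, gives the following form.

\begin{maincorollary}
Let $c\in\Z$ and let $Q_1,\dots,Q_k\in\Z[b]$ vanish at $0$. Every subset of $\N$ of positive upper logarithmic density contains
\[
\{a,\ a+Q_1(b),\ \dots,\ a+Q_k(b),\ a+cb+ab\}
\]
for some $a,b\in\N$. In particular, it contains $\{a,a+b,\dots,a+kb,a+ab\}$.
\end{maincorollary}

\subsection*{Overview of previous work}
Bergelson and Moreira \cite{BM} found $\{x+y,xy\}$ in dense subsets of countable fields by studying actions of the affine group. Kousek \cite{Kousek} extended this to $\{x+P(y),xy\}$, and proved recurrence along $\{x,x+y,xy\}$ when the translations act ergodically. Finite fields were treated by Shkredov \cite{Shkredov} and by Green and Sanders \cite{GS}. On the coloring side, Theorem \ref{thm:moreira} was followed by the theorems of Bowen and Sabok \cite{BS} and Alweiss \cite{Alweiss} over $\Q$, and by a recent preprint on Hindman's finite sums and products conjecture in $\N$ \cite{OpenAI}.

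The closest results are two recent density theorems in the integers. Richter \cite{Richter} proved that a set of positive upper logarithmic density contains $\{x+P(y),xy\}$ when $P(1)=0$. Richter and Tsinas \cite{RT} developed his analytic method to reach three-point configurations $\{x,x+P(y),xy^s\}$. Both papers also contain results that ours do not cover; for instance, we consider only $s=1$. To our knowledge, the density problem was open for two or more polynomials, already for $\{x,\,x+(y-1),\,x+2(y-1),\,xy\}$.

\subsection*{Discussion of main results}
Let $R$ be $\Z$ or $K$. Both theorems follow from a recurrence theorem for actions of the maps $x\mapsto tx+h$. An orthogonality argument in the manner of K\'atai \cite{Katai} and of \cite{BM} replaces the additive factors by sequences of finite order. It then suffices to understand the projection $G(y,x)$ of $1_A(xy)$ onto such sequences in $y$. After averaging over the number of prime factors of $y$, this projection satisfies $G(py,x)=G(y,px)$. Multiplicative averaging of this kind is also central to \cite{Richter}.

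The additive factors are known to be positive only when $y$ is close to $1$ in a system of finite order, but $G$ is defined only almost everywhere. Our way around this resembles an idea of Ackelsberg, Jamneshan, and Shalom \cite{AJS}. Adapting an argument of Lesigne, they move information from a typical point to a prescribed one by a group element. This proves that minimal systems of finite order are uniquely ergodic, and they then use unique ergodicity, instead of a structure theorem, to reorder iterated averages. In our setting, the functional equation moves the problem from the point $y=1$ to a typical point $y=p$, and unique ergodicity justifies reordering the averages, as in \cite{AJS}.

After this move the pattern consists of points such as $(h+y^{l-1}w^l,y)$ and $(h,y+y^2w)$, so it is no longer translation invariant. The next theorem handles such patterns. Let $\cQ$ be the set of maps $Q\colon R^2\times R\to R^2$, given by polynomials over $R$, with $Q(\gamma,0)=\gamma$. The algebra $\cN(R^n)$ of uniform limits of sequences of finite order, and its mean $M$, are defined in Section \ref{sec:prelim}.

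\begin{maintheorem}\label{thm:D}
Let $\varphi_1,\varphi_2,\ldots\in\cN(R^2)$ be bounded by $1$. Let $\cF\subseteq\cQ$ be finite, $r\in\N$, and $\eps>0$. There is a nonnegative $\varrho\in\cN(R^3)$ such that, for all $Q,Q'\in\cF$,
\begin{itemize}
\item[(i)] $|M(\varrho\cdot\varphi_i\circ Q)-M(\varphi_i)|\le\eps$ for every $i$;
\item[(ii)] $M(\varrho\cdot|\varphi_i\circ Q-\varphi_i\circ Q'|)\le\eps$ for every $i\le r$.
\end{itemize}
\end{maintheorem}

For $R=\Z$, the equidistribution we need is classical and due to Leibman \cite{Leibman}. The additive group of $K$ is not finitely generated, and there we argue dynamically from \cite{AJS}. We use a relative form of Abramov's orthogonality of quasi-eigenfunctions \cite{Abramov}, followed by a lifting through compact extensions in the style of Furstenberg \cite{Furstenberg}.

Two natural extensions are beyond our argument.

\begin{question}
Does Theorem \ref{thm:B} hold in positive characteristic?
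\end{question}

\begin{question}
Can the terms $xy^2,\dots,xy^k$ be added to the configuration in Theorem \ref{thm:B}?
\end{question}

\subsection*{Organization of the paper}
Section \ref{sec:prelim} collects facts about sequences of finite order and their means. Section \ref{sec:diagonal} proves an invariance property of polynomial orbits over $K$, and Section \ref{sec:weights} proves Theorem \ref{thm:D}. In Section \ref{sec:reform} we reduce Theorems \ref{thm:A} and \ref{thm:B} to one recurrence theorem, which is proved in Section \ref{sec:proof}.

\section{Preliminaries}\label{sec:prelim}

Throughout, $R$ is $\Z$ or a countable field $K$ of characteristic zero, and $S$ is $\N$ or $K\setminus\{0\}$ accordingly. A map from an abelian group, or a coset of one, to an abelian group is \emph{polynomial} if its iterated differences of some order vanish. Compositions of such maps are polynomial.

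\subsection{Systems and sequences of finite order}
Let $\Gamma$ be a countable abelian group and $(Z,T)$ a minimal $\Gamma$-system on a compact metric space. An \emph{$n$-cube} is a limit of tuples $(T^{\omega\cdot\gamma}z)_{\omega\in\{0,1\}^n}$ with $\gamma\in\Gamma^n$ and $z\in Z$. The system has \emph{order $d$} if each vertex of a $(d+1)$-cube is determined by the others. In that case $\gamma\mapsto F(T^\gamma z)$, with $F\in C(Z)$, is a \emph{sequence of order $d$}. The uniform limits of sequences of finite order form a translation invariant $C^*$-algebra $\cN(\Gamma)$.

\begin{theorem}[{\cite[Theorem 4]{AJS}}]\label{thm:UE}
A minimal $\Gamma$-system of finite order has exactly one invariant probability measure.
\end{theorem}

Thus the averages of any $\varphi\in\cN(\Gamma)$ converge along all F\o lner sequences to the same limit. We also use the weak structure theorem; see \cite[\S7]{GGY} and \cite{GMV}.

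\begin{theorem}\label{thm:tower}
Let $Z$ be an inverse limit of minimal systems of finite order, and let $Z_l$ be its maximal factor of order $l$. Then $Z_0$ is a point and $Z=\varprojlim Z_l$. For each $l\ge1$, a compact abelian group $A_l$ acts freely on $Z_l$, commutes with $\Gamma$, and has quotient $Z_{l-1}$. If $(z_\omega)$ is an $(l+1)$-cube in $Z_l$ and $a_\omega\in A_l$, then $(a_\omega z_\omega)$ is a cube if and only if $\prod_\omega a_\omega^{(-1)^{|\omega|}}=1$.
\end{theorem}

The algebra $\cN(\Z^n)$ is the uniform closure of the \emph{nilsequences} $F(g(\cdot)\Lambda)$ \cite{GMV,Leibman}. Here $\Lambda$ is a lattice in a connected, simply connected nilpotent Lie group $\mathsf G$, the map $g\colon\Z^n\to\mathsf G$ is polynomial, and $F$ is Lipschitz. Since $g$ extends to a polynomial map on $\Q^n$,
\begin{equation}\label{eq:divide}
\varphi\in\cN(\Z^n),\ t\in\N\quad\Longrightarrow\quad 1_{t\mid h}\,\varphi(h/t,\cdot)\in\cN(\Z^n).
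\end{equation}

\begin{lemma}\label{lem:compose}
If $\varphi\in\cN(R^n)$ and $Q\colon R^m\to R^n$ is polynomial, then $\varphi\circ Q\in\cN(R^m)$.
\end{lemma}

\begin{proof}
For $R=\Z$ this is immediate from the description above. Let $R=K$, and let $\Z^\omega$ be the free abelian group of countable rank. A sequence on $\Z^\omega$ has order $d$ if and only if it is a uniform limit of sequences $F(g(\cdot)\Lambda)$, with $g$ a polynomial map into a filtered Lie group of degree $d$. One direction is \cite[Theorem 1.5 and Lemma 5.5]{CGS}, and the other is in \cite[\S3 and \S4.1]{AJS}.

We may assume that $\varphi$ has order $d$. Choose surjective homomorphisms $\alpha\colon\Z^\omega\to K^m$ and $\beta\colon\Z^\omega\to K^n$. Lifting the coefficients in the binomial expansion of $Q\circ\alpha$ gives a polynomial map $\tilde Q\colon\Z^\omega\to\Z^\omega$ with $\beta\circ\tilde Q=Q\circ\alpha$. By the characterization, $\varphi\circ\beta\circ\tilde Q$ has finite order. Its orbit closure is that of $\varphi\circ Q$, with $\Z^\omega$ acting through $\alpha$, and the two actions have the same cubes.
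\end{proof}

\subsection{Means}
Fix a nonprincipal ultrafilter $\mathcal U$ on $\N$. We use four means, denoted $\m,\m^0,\m^1,\pi$. A subscript indicates the variable being averaged. For $R=K$, all four are the $\mathcal U$-limit of the averages along a double F\o lner sequence $\Psi$.

For $R=\Z$, let $W=W(v)$ be the product of the primes up to $v$, and put
\begin{gather*}
\m(f)=\lim_{N\to\mathcal U}\frac1N\sum_{n\le N}f(n),\qquad \m^a(f)=\lim_{j\to\mathcal U}\m_n f(a+j!\,n)\quad(a=0,1),\\
\pi(f)=\lim_{j\to\mathcal U}\lim_{v\to\mathcal U}\lim_{N\to\mathcal U}\frac{\sum_p f(p)/p}{\sum_p1/p}.
\end{gather*}
The last two sums run over the primes $p\le N$ with $p\equiv1\pmod{j!\,W}$.

To reorder these means we need a uniform modulus in Leibman's theorem. A \emph{subnilmanifold} is a closed orbit of a closed connected subgroup of $\mathsf G$. A sequence is \emph{totally equidistributed} in it on a coset $C\subseteq\Z^r$ if it is equidistributed in it along every F\o lner sequence of every finite index coset contained in $C$.

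\begin{lemma}\label{lem:modulus}
For every polynomial $g\colon\Z^n\to\mathsf G$ there is $q\in\N$ with the following property. If $g'\colon\Z^r\to\mathsf G$ arises from $g$ by fixing $n-r\ge0$ variables, then on each coset of $q\Z^r$ the sequence $g'\Lambda$ lies in, and is totally equidistributed in, a subnilmanifold.
\end{lemma}

\begin{proof}
The lattice $\Lambda$ and the values of $g$ lie in a finitely generated group $\Delta$. Choose an additive lattice $\mathfrak l\subseteq\log\Lambda$ in the Lie algebra. By the Baker--Campbell--Hausdorff formula, the coordinates of the elements of $\log\Delta$ in a basis of $\mathfrak l$ lie in a finitely generated group $B\subseteq\mathbb R$. Choose $q_1$ with $B\cap\Q\subseteq q_1^{-1}\Z$.

Write $g'=g'(0)u$. Suppose that $u$ takes values in $H\cap\Delta$, where $H$ is a connected rational subgroup; initially $H=\mathsf G$. Suppose that $u\Lambda$ is not totally equidistributed in $H\Lambda/\Lambda$. By \cite{Leibman}, equidistribution is detected on the torus $H/[H,H](H\cap\Lambda)$. So Weyl's criterion gives a continuous homomorphism $\eta\colon H\to\mathbb R$ with $\eta(H\cap\Lambda)=\Z$ such that the polynomial $\eta\circ u$ takes rational values.

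The functional $\eta\circ\exp$ is integral on the saturated sublattice $\mathfrak l\cap\log H$, so it extends to a functional integral on $\mathfrak l$. Hence $\eta\circ u$ takes values in $B\cap\Q$. It is therefore periodic modulo $1$, with period $q_1(\deg\eta\circ u)!$. On each coset of this period, reparametrize and renormalize so that $u(0)=1$. Then $\eta\circ u$ is integer valued. Choose $\lambda\in H\cap\Lambda$ with $\eta(\lambda)=1$ and replace $u$ by $u\lambda^{-\eta\circ u}$. This map has the same orbit, has bounded degree, and takes values in $\ker\eta\cap\Delta$. The procedure stops after at most $\dim\mathsf G$ steps, and none of the periods depends on the fixed variables.
\end{proof}

The next theorem is a standard consequence of the Gowers uniformity of the primes \cite{GT,GTZ}. For case (b), see \cite[Theorem 2.2 and Lemma 3.5]{FHK}. Let $\vartheta_v(n)$ equal $\frac{\phi(W)}W\log(Wn+1)$ if $Wn+1$ is prime, and $0$ otherwise.

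\begin{theorem}\label{thm:GTZ}
Let $\mathcal C$ be one of the following classes.
\begin{itemize}
\item[(a)] The nilsequences $F(g(n)\Lambda)$ on $\Z$ with $\mathsf G,\Lambda,F$ fixed and $g$ of bounded degree.
\item[(b)] The sequences $\int\prod_{i\le d}f_i(T^{q_i(n)}x)\,d\mu$, over all measure-preserving $\Z$-systems, functions $|f_i|\le1$, and $q_i\in\Z[n]$ of degree at most $d$, with $d$ fixed.
\end{itemize}
Then for every $q\in\N$,
\[
\lim_{v\to\infty}\limsup_{N\to\infty}\ \sup_{c\in\mathcal C}\Big|\frac1N\sum_{n\le N,\ q\mid n}(\vartheta_v(n)-1)c(n)\Big|=0.
\]
\end{theorem}

The estimate passes to the pointwise closed convex hull of $\mathcal C$. Suppose that $n\mapsto c(Wn+1)$ lies in this hull for large $v$, and has mean $\ell$ along the multiples of $j!$ for large $j$. Then, by partial summation, the averages defining $\pi(c)$ converge to $\ell$.

From now on, variables named $h,w,y,p$ are averaged with $\m,\m^0,\m^1,\pi$ respectively, and we omit the superscripts.

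\begin{proposition}[Interchange of means]\label{prop:fubini}
Let $\varphi\in\cN(R^n)$, and assign one of $\m,\m^0,\m^1$ to each variable. The iterated mean $M(\varphi)$ is independent of the order, and does not change if some copies of $\m^1$ are replaced by $\pi$. If $\varphi_x\in\cN(R^n)$ is uniformly bounded and measurable in $x$, then each such iterated mean of $\int\varphi_x\,d\mu(x)$ equals $\int M(\varphi_x)\,d\mu(x)$.

Moreover, for $\varphi\in\cN(R)$, $\psi\in\cN(R^2)$, $t\in S$, an integer $n\ge0$, and $s\in R[y,w]$,
\begin{equation}\label{eq:subst}
\begin{gathered}
M(\varphi(1+tw))=M(\varphi(y_1\cdots y_L))=M(\varphi(y)),\\
M\big(\psi(h+s(y,w),\,y+ny^2w)\big)=M(\psi(h,y)).
\end{gathered}
\end{equation}
\end{proposition}

\begin{proof}
If a sequence and all its slices have means along all F\o lner sequences, then its iterated averages converge at every stage and give its mean. For $R=K$, Theorem \ref{thm:UE} and Lemma \ref{lem:compose} therefore prove the first assertion.

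For $R=\Z$ we may assume that $\varphi$ is a nilsequence. By Lemma \ref{lem:modulus}, every partial mean is the ordinary mean of a slice over a product of sets $\Z$, $q\Z$, $1+q\Z$, with one $q$ for all slices. So the order is irrelevant. A partial mean, as a function of the next variable, lies in the closed convex hull of a class of type (a). Hence $\pi$ and $\m^1$ agree on it. In both cases the averages converge in the ordinary sense at every stage, so Fatou's lemma allows integration in $x$.

For \eqref{eq:subst}, average over $h$ first, which removes $s$. Then average over $w$, or over $y_L$. For $R=K$ the argument runs over all of $K$ when the other variables are nonzero. For $R=\Z$ it runs over a subprogression of $1+q\Z$, and total equidistribution applies.
\end{proof}

\subsection{Host--Kra factors}
Let $(R,+)$ act on a compact metric space $X$ by homeomorphisms $x\mapsto x+h$ preserving a probability measure $\mu$. Say that a bounded Borel function $f$ has \emph{finite order} if $h\mapsto f(x+h)$ lies in $\cN(R)$ for almost every $x$. These functions form an algebra. Let $\cZ$ be the $\sigma$-algebra they generate.

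\begin{proposition}\label{prop:PET}
Let $q_1,\dots,q_d\in R[n]$ be nonconstant, with nonconstant pairwise differences. If $f_1,\dots,f_d$ are bounded and $\E[f_i\mid\cZ]=0$ for some $i$, then the averages of $\prod_if_i(x+q_i(n))$ along any F\o lner sequence tend to $0$ in $L^2(\mu)$.
\end{proposition}

\begin{proof}
The conclusion is known when all Host--Kra seminorms of $f=f_i$ vanish: see \cite{Leibman2} for $\Z$ and \cite{BF} for $K$, applied to the ergodic components. The seminorm of order $l+1$ vanishes when $\int f\cdot\mathcal Df\,d\mu=0$, where $\mathcal Df$ is the dual function of that order \cite{HK}. So it suffices to show that $\mathcal Df$ has finite order.

On an ergodic component, $\mathcal Df$ is the dual function of the projection $F$ of $f$ to the Host--Kra factor of order $l$. This factor has a minimal topological model $Z$ of order $l$; see \cite[Theorem 5.11]{CS} and \cite[\S6]{AJS}. For $z\in Z$, the $(l+1)$-cubes with first vertex $z$ carry a unique measure $\zeta_z$ invariant under the face transformations. Its other marginals are the invariant measure of $Z$ \cite[\S7.1]{AJS}. Uniqueness makes $z\mapsto\zeta_z$ continuous. For continuous $F$, the value $\mathcal DF(z)$ is the integral against $\zeta_z$ of a product of copies of $F$ and $\overline F$. Thus $\mathcal DF$ is continuous. By the marginal property, bounded $L^1$ approximation of $F$ gives uniform approximation of $\mathcal DF$. Hence $\mathcal DF$ has a continuous version for every bounded $F$.
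\end{proof}

\section{Polynomial orbits are invariant under diagonal rotations}\label{sec:diagonal}

In this section $R=K$ and $V=K^2$. Fix a $V$-system $Z$ as in Theorem \ref{thm:tower}, with invariant measure $\nu$, and a point $z_*\in Z$. By uniqueness, the image of $\nu$ in $Z_l$ is $A_l$-invariant.

Let $\Omega$ be the spectrum of $\cN(V\times K)$, with the probability measure $\PP$ that represents $M$. By Lemma \ref{lem:compose}, for every polynomial $Q\colon V\times K\to V$ the map $(\gamma,w)\mapsto T^{Q(\gamma,w)}z_*$ extends continuously to $z_Q\colon\Omega\to Z$. Write $z_Q^{(l)}$ for its projection to $Z_l$, and omit the subscript when $Q(\gamma,w)=\gamma$.

The maps $(\gamma,w)\mapsto(\gamma+v,w)$ and $(\gamma,w)\mapsto(\gamma,tw)$, for $v\in V$ and $t\ne0$, induce commuting measure-preserving homeomorphisms $\sigma_v$ and $D_t$ of $\Omega$. With $Q_t(\gamma,w)=Q(\gamma,tw)$, we have $z_Q\circ D_t=z_{Q_t}$.

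\begin{theorem}\label{thm:diagonal}
For every $l\ge1$, the joint law of $(z_Q^{(l)})_{Q\in\cQ}$ is invariant under the diagonal action of $A_l$.
\end{theorem}

We will show that a relation among these variables persists when $w$ is set to $0$, where they all coincide.

\subsection{Specializing relations}

\begin{lemma}\label{lem:zeros}
A polynomial map from a $\Q$-vector space to an abelian group that vanishes on a set of positive upper Banach density is identically zero.
\end{lemma}

\begin{proof}
Induct on the degree, the constant case being clear. If $B$ is the zero set, then $B\cap(B-v)$ has positive upper Banach density for a syndetic set of $v$. By induction, the difference of the map along each such $v$ vanishes. So the periods of the map form a subgroup of finite index, which by divisibility is the whole space.
\end{proof}

Let $\cI$ be the $\sigma$-algebra of sets invariant under all $\sigma_v$. Let $\cB\supseteq\cI$ be a $\sigma$-algebra invariant under all $\sigma_v$ and $D_t$. For measurable $F\colon\Omega\to S^1$, put $\partial_vF=(F\circ\sigma_v)\overline F$. Let $\Sigma(F)$ be the largest set in $\cI$, modulo null sets, on which $F$ agrees with a $\cB$-measurable function. In a countable group of such functions, those with $\theta\in\Sigma(F)$ form a subgroup for almost every $\theta\in\Omega$.

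\begin{lemma}\label{lem:abramov}
If for some $s\ge0$ all functions $\partial_{v_1}\cdots\partial_{v_s}F$ are $\cB$-measurable, then $\E[F\mid\cB]=0$ outside $\Sigma(F)$.
\end{lemma}

\begin{proof}
Induct on $s$, the case $s=0$ being trivial. For almost every $\theta$, the set $V(\theta)=\{v:\theta\in\Sigma(\partial_vF)\}$ is a subgroup. It is either $V$ or of infinite index. Let $B\in\cI$ be the set where $V(\theta)\neq V$, and put $u=F\,\overline{\E[F\mid\cB]}$. The inductive hypothesis for $\partial_vF$ gives
\[
\Big|\int_B(u\circ\sigma_v)\,\overline u\,d\PP\Big|\le\PP(B\cap\Sigma(\partial_vF)).
\]
The F\o lner averages of the right side tend to $0$. By the mean ergodic theorem, $\E[u\mid\cI]=0$ on $B$. Since $\E[u\mid\cB]=|\E[F\mid\cB]|^2$, we get $\E[F\mid\cB]=0$ on $B$.

Outside $B$, every $\partial_vF$ is $\cB$-measurable, so $u$ is invariant there. On the invariant set $\{u\ne0\}\setminus B$, the function $F=u/\overline{\E[F\mid\cB]}$ is $\cB$-measurable.
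\end{proof}

\begin{lemma}\label{lem:specialize}
Let $F$ be as in Lemma \ref{lem:abramov}, and put $F_t=F\circ D_t$ for $t\neq0$. Suppose $F_0\colon\Omega\to S^1$ is such that $t\mapsto F_t$ is polynomial on $K$ modulo $\cB$-measurable functions. If $\E[F_0\mid\cB]=0$, then $\E[F\mid\cB]=0$.
\end{lemma}

\begin{proof}
Otherwise, by Lemma \ref{lem:abramov}, the sets $\Sigma(F_t)=D_t^{-1}\Sigma(F)$, $t\neq0$, have the same positive measure. By Fatou's lemma, $\{t:\theta\in\Sigma(F_t)\}$ has positive upper Banach density for a set of $\theta$ of positive measure. For such $\theta$, apply Lemma \ref{lem:zeros} to $t\mapsto F_t$ modulo the subgroup $\{F':\theta\in\Sigma(F')\}$. This gives $\theta\in\Sigma(F_0)$. But $|\E[F_0\mid\cB]|=1$ on $\Sigma(F_0)$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:diagonal}}
Choose Borel $A_j$-equivariant maps $a_j\colon Z_j\to A_j$, and put $F_\xi=\xi\circ a_j$ for $\xi\in\widehat A_j$. For a finitely supported family $\Xi=(\xi_Q)_{Q\in\cQ}$ in $\widehat A_j$, put
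\[
F_\Xi=\prod_QF_{\xi_Q}(z_Q^{(j)}),\qquad\Xi_0=\prod_Q\xi_Q.
\]
For $j\le l$, let $\cB_{j,l}$ be generated by $\cI$, by $z^{(l)}$, and by all $z_Q^{(j)}$ with $Q\in\cQ$. Let $\cQ^+=\cQ+V$. This is a coset of a group of polynomials, and it is stable under translation of $\gamma$ and dilation of $w$. Since $z_{Q+v}=T^vz_Q$, each $\cB_{j,l}$ is invariant under all $\sigma_v$ and $D_t$.

We claim that for $1\le j\le l$ and $\xi\in\widehat A_l$,
\begin{equation}\label{eq:special}
\begin{aligned}
&\E\big[F_\xi(z^{(l)})F_{\Xi_0}(z^{(j)})\mid\cB_{j-1,l-1}\big]=0\\
&\qquad\Longrightarrow\quad\E\big[F_\xi(z^{(l)})F_\Xi\mid\cB_{j-1,l-1}\big]=0.
\end{aligned}
\end{equation}
If $Q$ runs over a $(j+1)$-dimensional parallelepiped in $\cQ^+$, the points $z_Q^{(j)}$ form a cube. By Theorem \ref{thm:tower}, for $\xi'\in\widehat A_j$ the alternating product of $F_{\xi'}$ over this cube depends only on its projection to $Z_{j-1}$. So $Q\mapsto F_{\xi'}(z_Q^{(j)})$ is polynomial on $\cQ^+$ modulo $\cB_{j-1,l-1}$-measurable functions. The maps $v\mapsto Q(\cdot+v,\cdot)$ and $t\mapsto Q_t$ are polynomial, and the class of $F_\xi(z^{(l)})$ is fixed by $\sigma_v$ and $D_t$. Since $Q_0(\gamma,w)=\gamma$, Lemma \ref{lem:specialize} gives \eqref{eq:special}.

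Now let $\xi\in\widehat A_l$ be nontrivial. We show by induction on $j$ that
\begin{equation}\label{eq:orth}
\E[F_\xi(z^{(l)})\mid\cB_{j,l-1}]=0\qquad(0\le j\le l-1).
\end{equation}
Unique ergodicity of $Z$ makes $z$ independent of $\cI$, and the law of $z^{(l)}$ is $A_l$-invariant. This gives the case $j=0$. For $1\le j\le l-1$, the function $F_{\Xi_0}(z^{(j)})$ is $\cB_{j-1,l-1}$-measurable. So the case $j-1$ verifies the hypothesis of \eqref{eq:special} for every $\Xi$. Products of the $F_\Xi$ with $\cB_{j-1,l-1}$-measurable functions span a dense subspace of $L^2(\cB_{j,l-1})$, and \eqref{eq:orth} follows.

Finally, use \eqref{eq:special} with $j=l$ and $\xi$ trivial. Together with \eqref{eq:orth}, it gives $\E[F_\Xi\mid\cB_{l-1,l-1}]=0$ whenever $\Xi_0\ne1$. Diagonal rotation by $a\in A_l$ multiplies $F_\Xi$ by $\Xi_0(a)$ and fixes all $z_Q^{(l-1)}$. Hence it preserves the joint law. \qed

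\section{Weights near the diagonal}\label{sec:weights}

\subsection{Proof of Theorem \ref{thm:D} for fields}
Choose $Z$ and $z_*$ so that every $\varphi_i$ comes from a continuous function on $Z$, also written $\varphi_i$. We keep the notation of Section \ref{sec:diagonal}. A \emph{weight of level $l$} is a bounded nonnegative Borel function $\varrho$ of $(z_Q^{(l)})_{Q\in\cQ}$ with $\E[\varrho\mid z]=1$. Averaging over the groups $A_{l'}$, $l'>l$, and using Theorem \ref{thm:diagonal}, we get
\begin{equation}\label{eq:level}
\E[\varrho\,\varphi(z_Q)]=\E\big[\varrho\,\E_\nu[\varphi\mid Z_l](z_Q)\big]\qquad(\varphi\in C(Z),\ Q\in\cQ).
\end{equation}
In particular, every $z_Q$ has law $\nu$.

\begin{lemma}\label{lem:lift}
Given a finite set $\cF\subseteq\cQ$, finitely many bounded Borel functions $\varphi$ on $Z_l$, and $\eps>0$, there is a weight $\varrho$ of level $l$ with $\E[\varrho\,|\varphi(z_Q)-\varphi(z)|]<\eps$ for each $\varphi$ and each $Q\in\cF$.
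\end{lemma}

\begin{proof}
For $l=0$ take $\varrho=1$. Let $l\ge1$. Write each $\varphi$ as $\varphi'+e$, with $\varphi'$ continuous and $\int|e|\,d\nu<\eps/5$. Let $e^\flat$ be the function on $Z_{l-1}$ obtained by averaging $|e|$ over $A_l$. Give $Z_l$ an $A_l$-invariant metric, and choose $\eta>0$ so that each $\varphi'$ varies by less than $\eps/5$ at distances below $\eta$. For $t\in\N$, consider the open set
\[
O_t=\{\operatorname{dist}(z^{(l)}_{Q_t},z^{(l)})<\eta\text{ for all }Q\in\cF\}.
\]

Let $\Omega_0$ be the compact set on which $z_Q^{(l-1)}=z^{(l-1)}$ for all $Q\in\cQ$. At a point of $\Omega_0$, write $z_Q^{(l)}=b_Qz^{(l)}$ with $b_Q\in A_l$. By Theorem \ref{thm:tower}, $Q\mapsto b_Q$ is polynomial. So $t\mapsto(b_{Q_t})_{Q\in\cF}$ is a polynomial sequence in a compact abelian group, trivial at $t=0$. Such a sequence returns to every neighborhood of the identity at some $t\in\N$. Hence the sets $O_t$ cover $\Omega_0$, and finitely many of them, say $O_1,\dots,O_{t_0}$, suffice. By compactness again, the indicator of the complement of their union is bounded by a finite sum of terms $|\psi(z_Q)-\psi(z)|$, with $\psi\in C(Z_{l-1})$ and $Q\in\cQ$.

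Apply the inductive hypothesis, with a parameter $\eps'$, to these functions $\psi$ and the functions $e^\flat$. Use the maps $Q$ just obtained, together with $Q_t$ for $Q\in\cF$ and $t\le t_0$. Call the resulting weight $\varrho'$. Let $\chi_t$ be the indicator of the event that $t\le t_0$ is the least index for which $O_t$ occurs, assigning the uncovered points to $t=1$. Put
\[
\varrho=\sum_{t\le t_0}(\varrho'\chi_t)\circ D_{1/t}.
\]
This is a weight of level $l$, because $D_t$ preserves $\PP$ and $z$. Each $\varrho'\chi_t$ is invariant under the diagonal action of $A_l$. So for $Q\in\cF$, Theorem \ref{thm:diagonal} gives
\[
\E[\varrho\,|e|(z_Q)]=\sum_t\E[\varrho'\chi_t\,e^\flat(z_{Q_t})]\le\E[\varrho'e^\flat(z)]+t_0\eps'<\eps/5+t_0\eps'.
\]
Also $\E[\varrho\,|e|(z)]<\eps/5$, and $\E[\varrho\,|\varphi'(z_Q)-\varphi'(z)|]\le\eps/5+O(\eps')$. Take $\eps'$ small.
\end{proof}

Choose $l$ so that $\varphi_1,\dots,\varphi_r$ are uniformly within $\eps/8$ of continuous functions on $Z_l$. The weights of level $l$ satisfying (ii) with $\eps/2$ form a convex set. To each of them associate the tuple of densities $(\E[\varrho\mid z_Q^{(l)}])_{Q\in\cF}\in L^1(Z_l)^{\cF}$. By Lemma \ref{lem:lift}, the constant tuple $1$ is in the weak closure of these tuples. By convexity it is in their norm closure. With \eqref{eq:level}, this gives a weight satisfying both (i) and (ii) with $\eps/2$. Approximate it in $L^1(\PP)$ by a nonnegative element of $C(\Omega)=\cN(K^3)$. \qed

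\subsection{Proof of Theorem \ref{thm:D} for the integers}
We construct $\varrho$ with $M(\varrho\cdot\varphi\circ Q)=M(\varphi)$ for every nilsequence $\varphi$ and every $Q\in\cF$. By approximation, we may therefore assume that $\varphi_1,\dots,\varphi_r$ are nilsequences coming from one polynomial $g\colon\Z^2\to\mathsf G$.

Take a modulus $q$ from Lemma \ref{lem:modulus} that works for both $g$ and $(g\circ Q)_{Q\in\cF}$. Fix a residue $a$, and consider the coset
\[
C=\{(h,y,w):h\equiv a,\ y\equiv1,\ w\equiv0\pmod q\}.
\]
On $C$, the two orbits are totally equidistributed in subnilmanifolds $Y\subseteq\mathsf G/\Lambda$ and $Y_\cF\subseteq(\mathsf G/\Lambda)^\cF$. These are orbits of connected groups $H$ and $H_\cF$.

On $C$ we have $Q(\gamma,w)\equiv\gamma\pmod q$, so $Y_\cF\subseteq Y^\cF$. Setting $w=0$ shows that $Y_\cF$ contains the diagonal of $Y$. The actions are locally free, so comparing tangent spaces gives
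\begin{equation}\label{eq:diagH}
\operatorname{diag}(H)\subseteq H_\cF\subseteq H^\cF.
\end{equation}
Convolve the Haar measure of the diagonal with a continuous probability density on $H_\cF$ supported close to the identity. The result has a continuous density $\varrho_C$ on $Y_\cF$, is supported near the diagonal, and has all marginals equal to the Haar measure of $Y$. Define $\varrho$ on each of the $q$ cosets $C$ by evaluating $\varrho_C$ along the orbit, and let $\varrho=0$ elsewhere. Then $\varrho\in\cN(\Z^3)$, and (ii) holds if the supports are small enough.

Now let $\varphi$ be any nilsequence, coming from $g'$. Repeat the construction of subnilmanifolds for $(g,g')$, with a modulus divisible by $q$. On each finer coset $C'\subseteq C$ this gives $Y',Y'_\cF,H',H'_\cF$, where $Y'$ and $Y'_\cF$ project onto $Y$ and $Y_\cF$. Form the fiber product $Y_\cF\times_YY'$ using the coordinate $Q$.

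The group $H'_\cF$ acts transitively on this fiber product. Indeed, it is transitive on $Y_\cF$. By \eqref{eq:diagH} for $H'$, the stabilizer of a diagonal point of $Y_\cF$ is transitive on the fiber of $Y'\to Y$ above that point. Hence the fiber product has a unique invariant probability measure, namely the relatively independent joining of the Haar measures. The Haar measure of $Y'_\cF$ projects to it. Since $\varrho_C$ has Haar marginals, the mean of $\varrho\cdot\varphi\circ Q$ on $C'$ is the Haar integral over $Y'$ of the function defining $\varphi$. This is the mean of $\varphi$ on $C'$. Averaging over the cosets $C'$ proves the claim. \qed

\begin{remark}\label{rem:countable}
In Theorem \ref{thm:D} we may take $\varrho$ to be the square of a polynomial, with rational coefficients, in the real and imaginary parts of the functions $\varphi_i\circ Q$. To see this, take $\varrho$ for $\eps/2$, condition it on the $\sigma$-algebra generated by these functions, and approximate its square root in $L^2$. Thus $\varrho$ can be chosen from a fixed countable list of expressions.
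\end{remark}

\section{Dynamical reformulation of the combinatorial results}\label{sec:reform}

For $t\in S$ write $|t|=[R:tR]$. This is $t$ for $R=\Z$ and $1$ for $R=K$.

\begin{definition}[Affine systems]
An \emph{affine system} is a compact metric space $X$ with a Borel probability measure $\mu$, a measure-preserving action $x\mapsto x+h$ of $(R,+)$ by homeomorphisms, and an action $x\mapsto tx$ of $S$ by continuous injections. With $X_t=tX$, we require that:
\begin{itemize}
\item[(i)] $t(x+h)=tx+th$;
\item[(ii)] the sets $X_t+h$, $h\in R/tR$, partition $X$, and $X_s\cap X_t=X_{st}$ if $sR+tR=R$;
\item[(iii)] $\int f(tx)\,d\mu=|t|\int_{X_t}f\,d\mu$ for bounded Borel $f$.
\end{itemize}
\end{definition}

For $R=\Z$, the functions $p1_{X_p}-1$, with $p$ prime, are orthogonal and have squared norm $p-1$. So their averages with weights $1/p$ tend to $0$ in $L^2(\mu)$; this is the Tur\'an--Kubilius argument. For both choices of $R$, the averages of $|p|1_{X_p}$ that define $\pi$ therefore tend to $1$ in $L^2(\mu)$. In particular,
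\begin{equation}\label{eq:TK}
\pi_p\int f(px)\,d\mu=\int f\,d\mu.
\end{equation}
Write $\pi^L(f)=\pi_{p_1}\cdots\pi_{p_L}f(p_1\cdots p_L)$.

\begin{theorem}[Dynamical reformulation of Theorems \ref{thm:A} and \ref{thm:B}]\label{thm:dyn}
Let $(X,\mu)$ be an affine system, let $E\subseteq X$ be Borel with $\mu(E)>0$, and let $P_1,\dots,P_k\in R[y]$ vanish at $1$. Then for some $L\ge2$,
\[
\pi^L_y\,\mu\{x:\ x,\ yx,\ x+P_1(y),\dots,x+P_k(y)\in E\}>0.
\]
\end{theorem}

\begin{proof}[Proof that Theorem \ref{thm:dyn} implies Theorems \ref{thm:A} and \ref{thm:B}]
Consider the smallest unital $C^*$-subalgebra of $\ell^\infty(R)$ that contains $1_A$ and is stable under passing from $f(n)$ to $f(n+h)$, $f(tn)$, and $1_{tR}(n)f(n/t)$. It is separable. Let $X$ be its spectrum, and let $E$ be the clopen set corresponding to $A$. Let $\mu$ be a limit of logarithmic averages, or of averages along $\Phi$, that realizes the upper density of $A$. This is an affine system, and the measure of a clopen set is at most the upper density of the corresponding subset of $R$.

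For $R=\Z$, the mean $\pi^L$ is carried by products of $L$ primes and vanishes on finite sets, which gives Theorem \ref{thm:A}. For $R=K$ we have $\pi^L=\pi$. Since $\mathcal U$ is arbitrary, Theorem \ref{thm:B} follows.
\end{proof}

The condition at $1$ cannot be omitted over a field either.

\begin{example}
On $X=\widehat K\times(S^1)^S$ with Haar measure, define for $x=(\psi,(\alpha_t)_t)$
\[
x+h=\big(\psi,(\alpha_t\psi(t^2h))_t\big),\qquad sx=\big(\psi(s\,\cdot),(\alpha_{st})_t\big).
\]
This is an affine system. Let $E=\{|\alpha_1-1|<\frac12,\ |\psi(1)+1|<\frac12\}$, a set of positive measure. If $x,x+y\in E$, then $|\psi(y)-1|<1$. If $yx\in E$, then $|\psi(y)+1|<\frac12$. So $E$ contains no triple $\{x,x+y,yx\}$. In particular, the ergodicity assumption in Kousek's recurrence theorem \cite{Kousek} cannot be removed.
\end{example}

\section{Proof of Theorem \ref{thm:dyn}}\label{sec:proof}

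Fix the data of the theorem and put $\delta=\mu(E)$. We may assume that $k\ge1$ and that the $P_i$ are distinct and nonzero. As they vanish at $1$, they and their differences are nonconstant. We suppose that the mean in the theorem is zero for every $L\ge2$, and derive a contradiction.

A mean on an algebra of bounded functions defines a probability space by Gelfand duality, and we use measure-theoretic language for it. Let $\cH_L$ be the $L^2$ space of the mean $\pi^L_y\int F(y,x)\,d\mu(x)$. For bounded $F$ and $t\in S$, put
\[
F_t(y,x)=|t|1_{X_t}(x)F(ty,x/t).
\]
By property (iii),
\begin{equation}\label{eq:peel}
\langle F,1_E(yx)\rangle_{\cH_{L+1}}=\pi_p\langle F_p,1_E(yx)\rangle_{\cH_L}.
\end{equation}

\subsection{A characteristic factor}

\begin{proposition}\label{prop:char}
Let $F(y,x)=f_0(x)\prod_{i=1}^kf_i(x+P_i(y))$ with $|f_i|\le1$. If $\E[f_i\mid\cZ]=0$ for some $i\ge1$, then $\langle F,1_E(yx)\rangle_{\cH_{L+1}}=0$ for all $L\ge1$.
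\end{proposition}

\begin{proof}
For $t,t'\in S$ with $tR+t'R=R$, we have
\begin{equation}\label{eq:katai}
\langle F_t,F_{t'}\rangle_{\cH_L}=\pi^L_y\int F(ty,t'x)\overline{F(t'y,tx)}\,d\mu(x).
\end{equation}
Call $(t,t')$ \emph{good} if all $P_i(ty)/t'-P_j(t'y)/t$ are nonconstant. Comparing leading coefficients shows that this fails for only finitely many ratios $t/t'$. We claim that \eqref{eq:katai} vanishes for good pairs.

Write $y=sp$, where $p$ is the innermost variable, and fix $s$. Then
\[
f_i(t'x+P_i(tsp))=f_i'\Big(x+\frac{P_i(tsp)-P_i(ts)}{t'}\Big),\qquad f_i'(x)=f_i(t'x+P_i(ts)),
\]
and similarly with $t$ and $t'$ exchanged. If $\varphi$ has finite order, then so does $1_{X_{t'}}(x)\varphi(x/t')$, by \eqref{eq:divide} or Lemma \ref{lem:compose}. Hence $\E[f_i\mid\cZ]=0$ implies $\E[f_i'\mid\cZ]=0$. For $R=K$, the claim now follows from Proposition \ref{prop:PET}. For $R=\Z$, put $p=Wn+1$ and take $t,t'$ to be primes, which is the only case needed. Once $v\ge t,t'$, the shifts are integer polynomials in $n$. By Proposition \ref{prop:PET}, the integral has mean zero along every progression of $n$. Theorem \ref{thm:GTZ}(b) gives the claim.

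For $R=K$, the $F_t$ have norm at most $1$, and each is orthogonal to all but boundedly many others. So their averages tend to $0$. For $R=\Z$, the $F_p$ are pairwise orthogonal for large primes $p$, and $\|F_p\|^2\le p$. So their average with weights $1/p$ has squared norm at most $(\sum1/p)^{-1}$, which tends to $0$. Now use \eqref{eq:peel}.
\end{proof}

Put $\tilde f=\E[1_E\mid\cZ]$ and
\[
\Theta(y,x)=1_E(x)\prod_{i=1}^k\tilde f(x+P_i(y)).
\]
Our assumption and Proposition \ref{prop:char} give
\begin{equation}\label{eq:zeroL}
\langle\Theta,1_E(yx)\rangle_{\cH_L}=0\qquad(L\ge2).
\end{equation}

\subsection{A multiplicative functional equation}
Let $\fA$ be the algebra of finite sums of products $a(x)\psi(y,x)$. Here $a$ and $\psi$ are bounded and Borel, and $(h,y)\mapsto\psi(y,x+h)$ lies in $\cN(R^2)$ for almost every $x$. Equip $\fA$ with the mean $\tau(F)=\int M(F(\cdot,x))\,d\mu(x)$.

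The algebra $\fA$ is stable under $F\mapsto F_t$, by \eqref{eq:divide} and Lemma \ref{lem:compose}. By Proposition \ref{prop:fubini}, $L^2(\fA)$ embeds isometrically in every $\cH_L$. Approximating $\tilde f$ by functions of finite order shows that $\Theta\in L^2(\fA)$.

For $F\in\fA$, define
\[
IF(p,y,x)=F(py,x),\qquad JF(p,y,x)=F(y,px).
\]
By \eqref{eq:subst} and \eqref{eq:TK}, these extend to isometries from $L^2(\fA)$ to the $L^2$ space of the mean $\pi_p\m_y\int d\mu$.

\begin{proposition}\label{prop:G}
There is $G\in L^2(\fA)$ with $0\le G\le1$ such that
\[
IG=JG,\qquad\tau(\Theta G)=0,\qquad\langle G,1_E(yx)\rangle_{\cH_1}\ge\delta^2.
\]
\end{proposition}

\begin{proof}
Let $G_L$ be the orthogonal projection of $1_E(yx)\in\cH_L$ to $L^2(\fA)$. This is a conditional expectation, so $0\le G_L\le1$. For $F\in\fA$, equation \eqref{eq:peel} gives
\[
\langle F,G_{L+1}\rangle=\pi_p\langle F_p,G_L\rangle=\langle IF,JG_L\rangle.
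\]
With an element $G'\in\fA$ in place of $G_L$, the second equality is property (iii). It extends to $L^2(\fA)$ because
\[
\pi_p|\langle F_p,G'\rangle|\le\|F\|_\infty\,\pi_p\,\tau(|G'|\,|p|1_{X_p})=\|F\|_\infty\tau(|G'|).
\]
Thus $G_{L+1}=UG_L$ for the contraction $U=I^*J$.

By the mean ergodic theorem, the Ces\`aro averages of the $G_L$ converge to the projection $G$ of $G_1$ onto the fixed space of $U$. Then $\langle IG,JG\rangle=\|G\|^2$, so $IG=JG$. Equation \eqref{eq:zeroL} gives $\tau(\Theta G)=0$. Finally, $U$ fixes the constants, so $\langle G,G_1\rangle=\|G\|^2\ge\tau(G_1)^2=\delta^2$ by \eqref{eq:TK}.
\end{proof}

Let $\chi\in\cH_1$ be the indicator of the event that $yx\in E$ and $G(y,x)>\delta^2/2$. By Proposition \ref{prop:G}, it has mean at least $\delta^2/2$.

\subsection{Moving to a typical multiplier}
Write $P_i(1+u)=\sum_{l=1}^Dc_{il}u^l$. For $j=(j_{il})\in\Z^{kD}$ and $n\ge0$, put
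\[
s_j(y,w)=\sum_{i,l}j_{il}c_{il}y^{l-1}w^l,\qquad Q_{j,n}(h,y,w)=\big(h+s_j(y,w),\,y+ny^2w\big).
\]
Then $Q_{j,n}\in\cQ$. Let $v_i(n)\in\Z^{kD}$ have coordinates $n^l$ at the places $(i,l)$ and zeros elsewhere.

From now on we work with functions of $(x,h,p,w)$ and the mean
\[
\E F=\pi_p\,\m_w\,\m_h\int F\,d\mu(x).
\]
Put $x_j=x+h+s_j(p,w)$. Then
\begin{equation}\label{eq:pattern}
px_j+P_i(1+npw)=px_{j+v_i(n)},
\end{equation}
and each $px_j$ has law $\mu$ by \eqref{eq:TK}. For $F\in\fA$, define
\[
F^{j,n}=F(p+np^2w,\,x_j)\quad(n\ge0),\qquad F_{j,n}=F(1+npw,\,px_j)\quad(n\ge1).
\]
The map $F\mapsto F^{j,0}$ extends isometrically to $\cH_1$. For $n\ge1$, translation invariance of $\mu$ and \eqref{eq:subst} with $t=np$ give
\[
\|F^{j,n}-F'_{j,n}\|_2=\|IF-JF'\|_2\qquad(F,F'\in\fA).
\]
So both maps extend to isometries on $L^2(\fA)$, which respect products of bounded functions, and $G^{j,n}=G_{j,n}$. It follows that $\E[\Theta_{j,n}G^{j,n}]=\tau(\Theta G)=0$. Since $\tilde f>0$ almost everywhere on $E$, equation \eqref{eq:pattern} shows that almost surely
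\begin{equation}\label{eq:vanish}
px_j,\ px_{j+v_1(n)},\dots,px_{j+v_k(n)}\in E\quad\Longrightarrow\quad G^{j,n}=0\qquad(n\ge1).
\end{equation}

By the multidimensional polynomial Szemer\'edi theorem \cite{BL}, there is $N$ such that every subset of $[N]^{kD}$ of density greater than $\delta^2/4$ contains $j,j+v_1(n),\dots,j+v_k(n)$ for some $j$ and some $n\in[N]$. Apply this to the set of $j$ with $\chi^{j,0}=1$. If its density exceeds $\delta^2/4$, then \eqref{eq:vanish} gives $j,n$ with $G^{j,n}=0$ and $G^{j,0}>\delta^2/2$. Therefore, almost surely,
\begin{equation}\label{eq:key}
\frac1{N^{kD}}\sum_{j\in[N]^{kD}}\chi^{j,0}\le\frac{\delta^2}4+\frac2{\delta^2}\sum_{j\in[N]^{kD}}\sum_{n\in[N]}|G^{j,n}-G^{j,0}|.
\end{equation}
We will contradict \eqref{eq:key} by integrating it against a weight from Theorem \ref{thm:D}.

\subsection{Choosing the weight}
Call a bounded Borel function $F(x,h,p,w)$ \emph{structured} if $F(x,\cdot)\in\cN(R^3)$ for almost every $x$. For such $F$ we have $\E F=\int M(F(x,\cdot))\,d\mu$. Let $\cK$ be the $L^2$ closure of the structured functions, and let $\Pi$ be the conditional expectation onto $\cK$. Let $\cK_2$ be the closure of the structured functions that do not depend on $w$, and $\cK_1$ the closure of those that depend on neither $p$ nor $w$. By \eqref{eq:subst}, composition with $Q_{j,n}$ is an isometry from $\cK_2$ to $\cK$.

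\begin{lemma}\label{lem:project}
If $F\in\cH_1$, then $\tilde F=\Pi F^{0,0}$ lies in $\cK_2$, and $\Pi F^{j,0}=\tilde F\circ Q_{j,0}$. If $F\in L^2(\fA)$, then $\Pi F^{j,n}=\tilde F\circ Q_{j,n}$ for all $n\ge0$.
\end{lemma}

\begin{proof}
Let $B(x,h,p)$ be bounded by $1$, and let $C$ be structured. For fixed $w'$, put $C_{w'}=C(\cdot,w')\in\cK_2$. For fixed $p$, take the weak mean over $w$ in the $L^2$ space of $(x,h)$ and apply Cauchy--Schwarz. Then interchange means by Proposition \ref{prop:fubini}. This gives
\[
|\langle C,B\rangle|^2\le\pi_p\m_{w'}\m_w\m_h\int C_w\overline{C_{w'}}\,d\mu=\m_{w'}\langle C,C_{w'}\rangle\le\|\operatorname{proj}_{\cK_2}C\|_2\,\|C\|_2.
\]
The outer inequality extends to all $C\in\cK$, so $\Pi B\in\cK_2$. The same argument, with $(p,w)$ in place of $w$, shows that $\Pi B\in\cK_1$ if $B$ depends only on $(x,h)$.

The substitution $h\mapsto h+s_j(p,w)$ is unitary and maps $\cK$ onto itself, so it commutes with $\Pi$. This proves the first assertion. For the second it suffices to take $F=a(x)\psi(y,x)$ as in the definition of $\fA$. Then $\psi^{j,n}=\psi^{0,0}\circ Q_{j,n}$ is structured. Also $\Pi a(x_j)=(\Pi a(x+h))\circ Q_{j,n}$, because $\Pi a(x+h)\in\cK_1$. Multiply these identities.
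\end{proof}

Let $\eps>0$. Choose $G'=\sum_{i\le r}a_i\psi_i\in\fA$ with $|\psi_i|\le1$ and $\|G-G'\|_2\le\eps$, and put $e=\min(1,|G-G'|)\in L^2(\fA)$. The functions $\tilde\chi,\tilde e\in\cK_2$ take values in $[0,1]$, with $\E\tilde\chi\ge\delta^2/2$ and $\E\tilde e\le\eps$.

Form a sequence of structured functions of $(x,h,p)$, all bounded by $1$, as follows. Start with $\psi_1^{0,0},\dots,\psi_r^{0,0}$. Then include the constant $1$, and sequences converging in $L^2$ to $\tilde\chi$ and to $\tilde e$. For almost every $x$, apply Theorem \ref{thm:D} to the resulting elements of $\cN(R^2)$, with
\[
\cF=\{Q_{j,n}:j\in[N]^{kD},\ 0\le n\le N\}
\]
and with error $\eps/(1+\sum_i\|a_i\|_\infty)$. Take the first admissible weight in the list of Remark \ref{rem:countable}. This choice is measurable in $x$. Outside a set of $x$ of measure less than $\eps$, it uses only finitely many entries of the list. Set the weight to $0$ on the exceptional set.

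We obtain a structured function $\varrho\ge0$ with $\E\varrho\le1+\eps$. By Lemma \ref{lem:project} and Theorem \ref{thm:D}, for all relevant $j$ and $n$,
\[
\E[\varrho\,\chi^{j,0}]\ge\frac{\delta^2}2-2\eps,\qquad\E[\varrho\,e^{j,n}]\le2\eps,\qquad\E\big[\varrho\,|(G')^{j,n}-(G')^{j,0}|\big]\le\eps.
\]
Since $0\le G\le1$, we have
\[
|G^{j,n}-G^{j,0}|\le e^{j,n}+e^{j,0}+|(G')^{j,n}-(G')^{j,0}|,
\]
and hence $\E[\varrho\,|G^{j,n}-G^{j,0}|]\le5\eps$. Multiplying \eqref{eq:key} by $\varrho$ and taking means gives
\[
\frac{\delta^2}2-2\eps\le(1+\eps)\frac{\delta^2}4+\frac{10N^{kD+1}}{\delta^2}\,\eps.
\]
The number $N$ does not depend on $\eps$, so this fails for small $\eps$. This proves Theorem \ref{thm:dyn}, and with it Theorems \ref{thm:A} and \ref{thm:B}. \qed

\end{document}
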